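\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{The Gleason problem on convex domains of low regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a bounded convex domain in $\CC^n$. For $n=2$ we solve the Gleason problem in $A(\Omega)$ and $H^\infty(\Omega)$ without any assumption on the boundary. For every $n\ge7$ we show that the problem can be unsolvable in both algebras, even if $\Omega$ is strictly convex with $C^1$-boundary. On linearly convex domains of any dimension, a Dini continuous normal is sufficient.
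\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $\Omega\subset\CC^n$ be a bounded domain, and let $R(\Omega)$ be either $H^\infty(\Omega)$ or the algebra $A(\Omega)$ of holomorphic functions that are continuous on $\overline\Omega$. The Gleason problem \cite{Gl} asks whether every $f\in R(\Omega)$ that vanishes at a point $p\in\Omega$ can be written as
\[ f=\sum_{j=1}^n (z_j-p_j)f_j,\qquad f_j\in R(\Omega). \]
If this holds for all $p$, then $\Omega$ has the \emph{Gleason $R$-property}.

Leibenzon (see \cite{Kh}) gave a positive answer for convex domains with $C^2$-boundary. Grang\'e \cite{Gr} and Backlund and F\"allstr\"om \cite{BF1} lowered the smoothness to $C^{1+\epsilon}$. Lemmers and Wiegerinck \cite{LW1} then proved both Gleason properties for bounded linearly convex domains with $C^{1+\epsilon}$-boundary. As far as we know, this has remained the best general criterion for convex and linearly convex domains; see \cite[\S1.1]{Ki} for a recent account. These results rest on the coefficients $f_j(z)=\int_0^1D_jf(\lambda z)\,d\lambda$, where $p=0$. Grang\'e showed that they can be unbounded on a convex domain with $C^1$-boundary. That does not exclude other coefficients, and on his domain others do exist, see \cite[\S6]{LW1} and \cite{LW2}.

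A second method, used by \O vrelid \cite{Ov} for strictly pseudoconvex domains, corrects a smooth solution by means of the $\overline\partial$-equation; see also \cite{FO,No,Cl}. Counterexamples to the Gleason problem were found by Backlund and F\"allstr\"om \cite{BF2}, but their domains are not convex.

The natural question is whether the theorem of \cite{LW1} needs its $\epsilon$, and whether convex domains need any smoothness at all. We prove the following.
\begin{itemize}
\item Every bounded convex domain in $\CC^2$ has both Gleason properties (Theorem \ref{T:two}).
\item For every $n\ge7$ there is a bounded strictly convex domain in $\CC^n$ with $C^1$-boundary that has neither (Theorem \ref{T:counter}). So $C^{1+\epsilon}$ cannot be replaced by $C^1$ in \cite{LW1}.
\item In every dimension, $C^{1+\epsilon}$ can be replaced by a Dini condition (Theorem \ref{T:dini}).
\end{itemize}
The last result only refines the method of \cite{LW1}; the first two need different ideas. We do not settle the convex case for $3\le n\le6$.

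In $\CC^2$ we extend functions from complex lines, using the theorem of Crouzeix and Palencia on the numerical range, and then average over parallel lines. The counterexample starts from a remark on the bidisc. If $z_1^d-z_2^d=z_1g_1+z_2g_2$ with $g_1,g_2$ homogeneous of degree $d-1$, then $g_1(1,\zeta)$ has mean $1$ over the $d$th roots of unity. Thus the coefficients must be large at points where the function vanishes. With five more variables we make $N$ such obstructions, of different degrees, act at the same points, while the sum of the functions stays bounded. By Parseval's identity the coefficients then have size at least a constant times $\sqrt N$. A category argument finishes the proof.

\section{Convex sets}

\noindent A domain is \emph{linearly convex} if each point of its complement lies on a complex hyperplane that misses the domain. Convex domains are linearly convex. We call a convex domain \emph{strictly convex} if its boundary contains no segment. Three known facts will be used.
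\begin{enumerate}
\item[(F1)] A function holomorphic near a compact convex subset of $\CC^n$ is a uniform limit of polynomials on that set (Oka--Weil).
\item[(F2)] If $n\ge2$, a bounded linearly convex domain with $C^1$-boundary meets complex lines in connected and simply connected sets \cite[\S4.6]{Ho}.
\item[(F3)] Let $T$ be a bounded operator on a Hilbert space, and let $W(T)=\{\langle Tx,x\rangle:\|x\|=1\}$. Then $\|P(T)\|\le(1+\sqrt2)\sup_{W(T)}|P|$ for every polynomial $P$ \cite{CP}.
\end{enumerate}
The constant in (F3) has recently been lowered to $2$ (see \cite{LS}), but its value is unimportant here.

\section{Definitions and auxiliary results}

\noindent We write $\|f\|_K=\sup_K|f|$ and $z\cdot z'=\sum z_jz_j'$. The Euclidean norm is $|\cdot|$, and $\UU_q$ is the group of $q$th roots of unity.

The first lemma uses Cole's way of representing a quotient of a uniform algebra on a Hilbert space, cf.\ \cite[\S50]{BD}.

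\begin{Lem}\label{L:slice}
Let $K\subset\CC^2$ be compact and convex, and let the line $z_2=c$ meet $K$. If $a$ is a polynomial with $|a|\le1$ on $K\cap\{z_2=c\}$, then there is a polynomial $q$ with $\|a+(z_2-c)q\|_K<3$.
\end{Lem}

\begin{proof}
Let $\Delta$ be the distance in $C(K)$ from $a$ to $I=(z_2-c)\CC[z_1,z_2]$. We may assume $\Delta>0$. By the Hahn--Banach theorem there are a probability measure $\mu$ on $K$ and a unimodular function $h$ such that, in $L^2(\mu)$, we have $h\perp I$ and $\langle a,h\rangle=\Delta$.

Let $\mathcal H$ be the orthogonal complement of $I$ in the closure of the polynomials, let $\Pi$ be the projection onto $\mathcal H$, and put $T_jx=\Pi(z_jx)$ for $x\in\mathcal H$. Since $I$ is an ideal, $T_2$ is multiplication by $c$ and $\Pi a=a(T_1,c)\Pi1$. For a unit vector $x\in\mathcal H$, convexity gives
\[ (\langle T_1x,x\rangle,c)=\int (z_1,z_2)\,|x|^2\,d\mu\in K. \]
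Hence $|a(\cdot,c)|\le1$ on $W(T_1)$. By (F3), $\Delta=\langle\Pi a,h\rangle\le\|a(T_1,c)\|\le1+\sqrt2$.
\end{proof}

\noindent The next lemma extends the remark on the bidisc to polyhedral norms. It is a smoothed form of Lagrange interpolation at the zeros of $P_c$.

\begin{Lem}\label{L:sample}
Let $\|z\|=\max_{1\le j\le r}|\ell_j(z)|$ be a norm on $\CC^2$, where the $\ell_j$ are pairwise non-proportional linear forms. Let $B$ be its closed unit ball. There are a point $z^*\in\partial B$, a probability measure $\nu$ on $\partial B$ and a constant $C_0>0$ with the following property.

For every $\epsilon>0$ there is an integer $J\ge2$ such that, for all large $d$, there exist homogeneous polynomials $P_0,\dots,P_{J-1}$ of degree $d$ and Borel functions $\chi_0,\dots,\chi_{J-1}\ge0$ on $\partial B$, with sum $1$, satisfying:
\begin{enumerate}
\item[(a)] $|P_c(z)|\le r\|z\|^d$ and $|P_c(z^*)|\ge\frac12$ for every $c$;
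\item[(b)] $\sum_c\int|P_c|\chi_c\,d\nu\le\epsilon$;
\item[(c)] for every $c$ and every homogeneous polynomial $\varphi$ of degree $d-1$,
\[ |\varphi(z^*)|\le C_0J\int|\varphi|\chi_c\,d\nu+\epsilon\|\varphi\|_B. \]
\end{enumerate}
\end{Lem}

\begin{proof}
Take $z^*\in\partial B$ at which only one form, say $\ell_1$, has modulus $1$. Put $z(\zeta)=z'+\zeta z^*$ with $z'$ independent of $z^*$, and regard polynomials in $z$ as functions of $\zeta\in\CC$. Let $V_j$ be the open set where $|\ell_j|$ exceeds all the other $|\ell_k|$. Then $V_1$ contains a neighborhood of infinity, so $\Gamma=\CC\setminus\bigcup V_j$ is compact.

Each set $\{|\ell_j|=|\ell_k|\}$ is a circle or a line. For fixed $j$ these sets are distinct, because no two forms are proportional. So, up to finitely many points, $\Gamma$ is a nonempty finite disjoint union of open arcs $\gamma$, on each of which exactly two forms $\ell_j,\ell_k$ have maximal modulus. The arc $\gamma$ separates $V_j$ from $V_k$; we order the pair and orient $\gamma$ as part of $\partial V_j$. Let $\nu$ be the image of normalized arc length on $\Gamma$ under the injective map $\zeta\mapsto\theta=z(\zeta)/\|z(\zeta)\|$.

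Let $q$ be large and $J=q^r$. We use $c=(c_1,\dots,c_r)\in\UU_q^r$ as the index. Put $P_c=\sum c_j\ell_j^d$, so that (a) holds for large $d$. On $\gamma$ put
\[ \tau=-\frac{c_k\ell_k^d}{c_j\ell_j^d},\qquad \chi_c=\frac{F(\tau)}J,\qquad
F(\tau)=\sum_{|m|<q}\Big(1-\frac{|m|}q\Big)\tau^m=\frac1q\Big|\frac{1-\tau^q}{1-\tau}\Big|^2 . \]
At the remaining points of $\partial B$ put $\chi_c=1/J$. Averaging over $c_k$ shows that $\sum_c\chi_c=1$.

Since $F(\tau)|1-\tau|^2\le4/q$, the Cauchy--Schwarz inequality gives $\sum_c\chi_c|1-\tau|\le2/\sqrt q$. On $\gamma$ the difference $|P_c(\theta)|-|1-\tau|$ tends to zero boundedly as $d\to\infty$. This proves (b), if first $q$ and then $d$ is large.

For (c), let $\|\varphi\|_B=1$. The function $\varphi/(c_j\ell_j^d)$ is holomorphic near $\overline{V_j}$, and on $\overline{V_j}$ its modulus is $|\varphi(\theta)|/\|z(\zeta)\|\le C$. Here and below $C$ depends only on the norm and on $z^*,z'$. For $j=1$ this function equals $\varphi(z^*)/(c_1\ell_1(z^*)^d\zeta)+O(\zeta^{-2})$ at infinity. Integrate over $\partial V_j$ and sum over $j$. Writing $\Phi=\varphi/(c_j\ell_j^d)$ on $\gamma$, we obtain
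\begin{equation}\label{E:res}
2\pi|\varphi(z^*)|=\Big|\sum_\gamma\int_\gamma\Phi\,(1+\tau^{-1})\,d\zeta\Big|.
\end{equation}
For fixed $m\ge1$, push $\gamma$ slightly into $V_j$, keeping its endpoints fixed. There $|\Phi|\le C$ and $|\tau|=|\ell_k/\ell_j|^d\to0$. Hence $\int_\gamma\Phi\tau^m\,d\zeta\to0$ as $d\to\infty$, uniformly in $\varphi$ and $c$. The same holds for $m\le-2$: push $\gamma$ into $V_k$, where $|\Phi/\tau|\le C$ and $|\tau|^{-1}\to0$. So replacing $1+\tau^{-1}$ by $F(\tau)$ changes the right side of \eqref{E:res} by at most $C/q+o(1)$. Taking absolute values inside the integrals gives (c), with $C_0$ independent of $q$ and $d$.
\end{proof}

\noindent\textbf{Definition.} Write the points of $\CC^n=\CC^2\times\CC^{n-2}$ as $(z,w)$. Let $\KK$ be the set of compact convex sets $K$ with $0\in\inte K$ such that
\[ (z,w)\in K\quad\Longrightarrow\quad (z,0)\in K\ \text{ and }\ (\xi z,w)\in K\ \text{ for all }|\xi|\le1. \]
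We give $\KK$ the Hausdorff metric. Let $\KK_M$ consist of those $K\in\KK$ for which every entire function $f$ with $f(0)=0$ can be written as
\begin{equation}\label{E:dec}
f=z\cdot G+w\cdot H\quad\text{on }\inte K,\qquad |G|,\,|H|\le M\|f\|_K,
\end{equation}
with holomorphic vector functions $G$ and $H$.

\medskip
\noindent The last assertion of the next lemma is Klee's theorem \cite{Kl}, adapted to $\KK$.

\begin{Lem}\label{L:baire}
$\KK$ is a Baire space and each $\KK_M$ is closed. The strictly convex sets with $C^1$-boundary form a residual subset of $\KK$.
\end{Lem}

\begin{proof}
If we drop the condition $0\in\inte K$ we get a complete metric space, in which $\KK$ is open. Suppose that $K_j\to K$ in $\KK$. Then $\|f\|_{K_j}\to\|f\|_K$, and each compact subset of $\inte K$ eventually lies in $\inte K_j$. So $\KK_M$ is closed by Montel's theorem.

The sets having two outer unit normals at distance $\ge1/m$ at some boundary point form a closed subset of $\KK$. It has empty interior, since adding a small Euclidean ball to $K$ preserves $\KK$ and makes the normals unique. The sets whose boundary contains a segment of length $\ge1/m$ also form a closed subset. It has empty interior, since adding a small multiple of $|\cdot|$ to the Minkowski functional preserves $\KK$ and gives strict convexity. Finally, a convex body with a unique normal at each boundary point has $C^1$-boundary.
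\end{proof}

\section{The key estimate in $\CC^2$}

\begin{Lem}\label{L:two}
Let $K\subset\CC^2$ be compact and convex, with
\[ \{|z_1|,|z_2|\le\delta\}\subset K\subset\{|z_1|,|z_2|\le R\}. \]
Every polynomial $f$ with $f(0)=0$ equals $z_1f_1+z_2f_2$, where $f_1,f_2$ are polynomials and $\|f_j\|_K\le14R\delta^{-2}\|f\|_K$.
\end{Lem}

\begin{proof}
Let $\|f\|_K=1$. Write $f=z_1a+z_2b$ with $b=f(0,z_2)/z_2$. By the maximum principle, $|a|\le2/\delta$ and $|b|\le1/\delta$ on $K\cap\{|z_2|\le\delta\}$. For $|c|\le\delta$, Lemma \ref{L:slice} gives a polynomial $q_c$ such that $F_c=a+(z_2-c)q_c$ satisfies $\|F_c\|_K<6/\delta$. A polynomial that works for $c$ also works for nearby values. By compactness we may therefore take $c\mapsto q_c$ to be a Borel map with finitely many values.

Let $m$ be normalized area measure on $\{|c|\le\delta\}$. Define the polynomials
\[ V=\int q_c\,dm(c),\qquad f_1=a+z_2V,\qquad f_2=b-z_1V. \]
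Clearly $f=z_1f_1+z_2f_2$. We have $V=U-a\psi$, where
\[ U(z)=\int\frac{F_c(z)}{z_2-c}\,dm(c),\qquad \psi(z_2)=\int\frac{dm(c)}{z_2-c}. \]
Since $\int|z_2-c|^{-1}dm(c)\le2/\delta$, we get $|U|\le12/\delta^2$ on $K$. The function $\psi$ equals $\bar z_2/\delta^2$ for $|z_2|\le\delta$ and $1/z_2$ elsewhere. So $|\psi|\le1/\delta$, while $\chi=1-z_2\psi$ takes values in $[0,1]$ and vanishes for $|z_2|\ge\delta$. The estimate now follows from
\[ f_1=\chi a+z_2U,\qquad f_2=\chi b+\psi f-z_1U. \qedhere \]
\end{proof}

\section{Failure of the estimate in higher dimensions}

\begin{Lem}\label{L:dense}
Let $n\ge7$ and $M\ge1$. Then $\KK\setminus\KK_M$ is dense in $\KK$.
\end{Lem}

\begin{proof}
Let $K_0\in\KK$. We shall construct a nearby set $K\in\KK$ and an entire function $f$ for which \eqref{E:dec} is impossible.

\medskip\noindent\emph{Step 1. Constants.}
The projection of $K_0$ to the $z$-space equals its section by $w=0$, and is the unit ball of a norm. Choose a norm as in Lemma \ref{L:sample} whose ball $B$ contains this section in its interior and is as close to it as we wish. With $r,z^*,\nu,C_0$ from that lemma, put $M_1=(6r+16)M\max(1,|z^*|)$. Fix an integer $N$, and then $\epsilon>0$, such that
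\begin{equation}\label{E:const}
N>\max(8,\,64C_0^2M_1^2),\qquad
\frac{\frac14-\epsilon M_1}{C_0}-N^2\epsilon M_1-2\epsilon\ge\frac1{8C_0}.
\end{equation}
Let $J$ be the integer that Lemma \ref{L:sample} gives for this $\epsilon$.

Write the first five coordinates of $w$ as $\rho x$, where $x=(u,v,s)\in\CC^2\times\CC^2\times\CC$. The functions that we construct depend on $w$ only through $x$, and $(z,x)$ denotes the point whose remaining coordinates are zero. Take $\rho>0$ so small that $3\rho M_1\le\frac18$ and $\{0\}\times\{|x|\le4\}\subset\inte K_0$. We shall have
\[ K_0\subset K\subset Z:=\operatorname{conv}\big(K_0\cup(B\times\{|x|\le3\})\big). \]
So $K$ is as close to $K_0$ as desired, if $B$ is close to the section and $\rho$ is small.

Consider the holomorphic functions bounded by $M_1$ on $\inte K_0$. Their homogeneous parts of a fixed degree in $z$ are holomorphic for all $z$ and $|x|<4$. By Cauchy's estimates, these parts form an equicontinuous family on $B\times\{|x|\le3\}$.

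\medskip\noindent\emph{Step 2. A random point.}
In Step 4 we shall choose, for each \emph{level} $l=1,\dots,N$, a degree $d_l$, a Borel partition of $\partial B$ into $S_l$ pieces, a number $\rho_l>0$, and integers $Q_l$ and $R_l$. Here $R_0=1$, and $R_l$ is a multiple of $JR_{l-1}$ with $R_l\ge JS_lR_{l-1}$. Let $P_{l,c}$ and $\chi_{l,c}$ be given by Lemma \ref{L:sample} with $d=d_l$.

Draw $\theta\in\partial B$ with law $\nu$. Given $\theta$, draw $c_1,\dots,c_N\in\{0,\dots,J-1\}$ independently, where $c_l=c$ with probability $\chi_{l,c}(\theta)$. Independently of these and of each other, draw uniformly
\[ a_l\in\UU_{R_l/J},\qquad \kappa_l\in\UU_{Q_l},\qquad \lambda\in\{|\lambda|=1\}. \]
Any tuple of values of these variables is called an \emph{outcome}. It is \emph{good} if $|P_{l,c_l}(\theta)|\le1/N$ for all $l$. By Lemma \ref{L:sample}(b) and Markov's inequality, the event $E$ that the outcome is good has probability at least $1-N^2\epsilon$.

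Let $n_l\in\{0,\dots,S_l-1\}$ be the number of the piece of level $l$ that contains $\theta$. Put
\[ b_0=1,\qquad b_l=b_{l-1}\exp\big(2\pi i(Jn_l+c_l)/R_l\big),\qquad t_l=a_lb_l. \]
This is a mixed radix expansion, so $b_l$ determines $n_j$, $c_j$ and $b_j$ for all $j\le l$. Given $\theta$ and $c_1,\dots,c_N$, the variable $t_l$ is uniformly distributed on
\begin{equation}\label{E:coset}
\{t\in\UU_{R_l}:\ t^{R_l/J}=\exp(2\pi ic_l/J)\}.
\end{equation}

Let $\alpha_l=(a_j,\kappa_j)_{j\le l}$, and let $\cA_l$ be the finite set of its values; $\cA_0$ consists of the empty sequence. To the elements $\alpha$ of $\cA_0\cup\dots\cup\cA_N$ we shall assign pairwise distinct points $s_\alpha$ of the unit circle, starting with $s_\emptyset=1$. Put
\[ A_{\alpha_l}=\sum_{j\le l}\rho_j\kappa_j\begin{pmatrix}1&0\\0&a_j\end{pmatrix},\qquad u_l=(1,b_l), \]
and define the following points of $\CC^5$:
\begin{align*}
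x_l&=(\lambda u_l,\ \lambda A_{\alpha_l}u_l,\ s_{\alpha_{l-1}}),\\
y_l&=(0,\ \rho_l\lambda\kappa_l(1,t_l),\ s_{\alpha_{l-1}}),\\
q_l&=(u_l,\ A_{\alpha_{l-1}}u_l,\ 0).
\end{align*}
Then $x_l=y_l+\lambda q_l$, so $x_l$ lies on the boundary of an analytic disc with center $y_l$. We shall have $\sum\rho_l\le1$. Hence $|q_l|\le2$, and the closed disc lies in $\{|x|\le3\}$.

\medskip\noindent\emph{Step 3. The function.}
A \emph{label} of level $l$ is a pair $g=(\alpha,t)\in\cA_{l-1}\times\UU_{R_l}$. Define $c(g)$ by $t^{R_l/J}=\exp(2\pi ic(g)/J)$. An outcome has the label $g_l=(\alpha_{l-1},t_l)$ at level $l$, and $c(g_l)=c_l$ by \eqref{E:coset}. With $\Lambda_l>0$ and integers $m_l\ge1$ still to be chosen, put
\begin{gather*}
L_g(x)=\frac{(1,\bar t\,)\cdot(v-A_\alpha u)}{2\rho_l},\qquad
W_g(x)=L_g(x)\exp\big(\Lambda_l(\bar s_\alpha s-1)\big),\\
h_g(x)=|L_g(x)|-1+\Lambda_l\re(\bar s_\alpha s-1).
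\end{gather*}
The function $h_g$ is convex, and $|W_g|\le\exp h_g$. Our function is
\[ f=\sum_{l=1}^Nf_l,\qquad f_l(z,x)=\sum_{g\text{ of level }l}W_g(x)^{m_l}P_{l,c(g)}(z). \]
It is entire, $f(0)=0$, and $f_l$ is homogeneous of degree $d_l$ in $z$.

\medskip\noindent\emph{Step 4. Choice of the parameters.}
Start with $d_0=\eta_0=1$ and $\delta_0=\frac14$. For $l=1,\dots,N$ make the following choices, in this order.

(i) Choose $0<\delta_l<\delta_{l-1}$ so small that the following holds for all $j<l$. First, $2\delta_lm_j\|h_g\|_Z\le1$ for the labels $g$ of level $j$. Second, $|P_{j,c}(z)-P_{j,c}(z')|\le1/N$ whenever $z,z'\in B$ and $\|z-z'\|\le3\delta_l$. Partition $\partial B$ into pieces of $\|\cdot\|$-diameter at most $\delta_l$.

(ii) Put $\rho_l=\eta_{l-1}/20$, and take $R_l$ so large that always $|b_l-b_{l-1}|\le\eta_{l-1}/20$.

(iii) Call \emph{reference points} of level $l$ the possible values of $x_l$ and of $y_1,\dots,y_l$, the points $(0,0,s_\alpha)$ with $\alpha\in\cA_{l-1}$, and $0$. At this stage $\kappa_l$ may be any unimodular number. Let $g=(\alpha,t)$ be a label of level $l$. A reference point with $s=s_\alpha$ is of one of two kinds. Either it is $(0,0,s_\alpha)$, and then $L_g=0$. Or it is $x_l$ or $y_l$ with $\alpha_{l-1}=\alpha$, and then $L_g=\lambda\kappa_l(1+\bar t\,t_l)/2$. At all other reference points $L_g$ is bounded, and $s$ lies in a finite subset of the closed unit disc that omits $s_\alpha$. So we can choose $\Lambda_l$ large, and then $\beta_l>0$, such that for all $g$ of level $l$
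\begin{equation}\label{E:ref}
\begin{cases}
h_g=0\text{ and }|W_g|=1&\text{at $x_l$ and $y_l$, if $g_l=g$},\\
h_g\le-2\beta_l&\text{at all other reference points}.
\end{cases}
\end{equation}

(iv) Take $m_l$ so large that $r\exp(1-m_l\beta_l\delta_l)$, multiplied by the number of labels of level $l$, is at most $1/N$.

(v) Take $d_l>d_{l-1}$ so large that Lemma \ref{L:sample} applies, and that
\[ m_lh_g+d_l(\|z\|-1)\le-m_l\beta_l\quad\text{on }K_0 \]
for all $g$ of level $l$. This is possible because $\max_{K_0}\|z\|<1$.

(vi) Choose $0<\eta_l\le\eta_{l-1}/2$ so small that moving $x$ by at most $\eta_l$ within $\{|x|\le3\}$ has two effects. It changes each $h_g$ of level $l$ by at most $\min(\beta_l,1/m_l)$. And, for $z\in B$, it changes each of the homogeneous parts of degree $d_l-1$ from Step 1 by at most $\epsilon$. Take $Q_l\ge4\pi/\eta_l$. Finally choose the points $s_\alpha$, $\alpha\in\cA_l$, distinct from each other and from the earlier ones, with $|s_{\alpha_l}-s_{\alpha_{l-1}}|\le\eta_l/20$.

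Summing geometric series, we find for every outcome that
\begin{equation}\label{E:close}
|x_N-x_l|\le\eta_l,\qquad |y_j-(0,0,s_{\alpha_{l-1}})|\le\eta_l\quad(j>l).
\end{equation}

\medskip\noindent\emph{Step 5. The set $K$ and the bound for $f$.}
Let $K$ be the closed convex hull of the following \emph{generators}:
\begin{enumerate}
\item[(I)] the points $(\xi\theta,x_N)$, for $|\xi|=1$ and all good outcomes;
\item[(II)] the points $(z,y_l)$, for $z\in B$, $1\le l\le N$ and all outcomes;
\item[(III)] the points of $K_0$ and of $B\times\{0\}$.
\end{enumerate}
Then $K\in\KK$ and $K_0\subset K\subset Z$. We claim that
\begin{equation}\label{E:upper}
\|f\|_K\le6r+16.
\end{equation}

Regard each generator as carrying the data that produced it. For a label $g$ of level $l$, let $X_g$ consist of the generators with $g_l=g$ that are of type (I), or of type (II) with this same $l$. The sets $X_g$ of one level are disjoint. By \eqref{E:ref}, \eqref{E:close}, (v) and (vi), the convex function $m_lh_g+d_l(\|z\|-1)$ is at most $1$ on $X_g$, and at most $-m_l\beta_l$ on all other generators.

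It suffices to estimate $f$ at the barycenter $(z,w)$ of a finitely supported probability measure $\sigma$ on the generators. By Lemma \ref{L:sample}(a) and convexity,
\begin{equation}\label{E:term}
|W_g^{m_l}P_{l,c(g)}|\le r\exp\big(1-m_l\beta_l(1-\sigma(X_g))\big)\quad\text{at }(z,w).
\end{equation}
Call $g$ \emph{active} if $\sigma(X_g)\ge1-\delta_l$. Each level has at most one active label. By (iv), the inactive labels contribute at most $1/N$ per level, hence at most $1$ in all. An active label contributes at most $3r$. This proves \eqref{E:upper} unless there are at least three active labels.

In that case let $g'$ and $g''$ be the active labels of the two highest levels $l<l'$. The set $Y=X_{g'}\cap X_{g''}$ has $\sigma(Y)\ge1-2\delta_l$ and consists of generators of type (I). On $Y$ the label $g'$ fixes $t_l$, and the label $g''$ fixes $\alpha_l$, in particular $a_l$. So $b_l=t_l/a_l$ is constant on $Y$. Consequently all $\theta$ that occur in $Y$ lie in one piece of level $l$, and the labels $g_j$ with $j<l$ are constant on $Y$.

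Let $g$ be an active label of level $j<l$. Since $\sigma(Y)>\frac12$ and $\sigma(X_g)>\frac12$, we have $Y\subset X_g$. Fix one of the points $\theta_0$ that occur in $Y$. Then $\|z-\xi\theta_0\|\le3\delta_l$ for some $|\xi|\le1$. Also $|P_{j,c(g)}(\theta_0)|\le1/N$, because the outcome is good. By homogeneity and (i), $|P_{j,c(g)}(z)|\le2/N$. Moreover $m_jh_g\le1$ on $Y$, so at the barycenter
\[ m_jh_g\le1+2\delta_lm_j\|h_g\|_Z\le2. \]
Thus $g$ contributes at most $2e^2/N<15/N$. Adding up, $|f(z,w)|\le1+6r+15$, which is \eqref{E:upper}.

\medskip\noindent\emph{Step 6. No bounded decomposition.}
Suppose that \eqref{E:dec} holds for $f$. By \eqref{E:upper}, both $H$ and $\varphi=z^*\cdot G$ are bounded by $M_1$. Let $\varphi_l$ be the homogeneous part of $\varphi$ of degree $d_l-1$ in $z$, and $H_l$ the part of $H$ of degree $d_l$. Apply Parseval's identity on the circles $\{(\xi z,w):|\xi|=1\}$ in $\inte K$, and pass to the boundary by continuity. At all points $(z,x)\in K$ with $|x|\le3$ this gives
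\begin{equation}\label{E:pars}
\sum_{l=1}^N|\varphi_l|^2\le M_1^2,\qquad |H_l|\le M_1.
\end{equation}

Comparing terms of degree $d_l$ in \eqref{E:dec}, we see that $f_l=\varphi_l+w\cdot H_l$ when $z=z^*$. At the generator $(z^*,y_l)$, the term of $f_l$ with label $g_l$ has modulus at least $\frac12$, by \eqref{E:ref} and Lemma \ref{L:sample}(a). The other terms add up to at most $1/N\le\frac18$, by \eqref{E:term} and (iv). Since $|w\cdot H_l|\le3\rho M_1\le\frac18$, we get
\[ |\varphi_l(z^*,y_l)|\ge\tfrac14\quad\text{for every outcome.} \]

The point $y_l$ is a function of $\alpha_{l-1}$, $\lambda\kappa_l$ and $t_l$. By \eqref{E:coset}, its conditional law given $\theta,c_1,\dots,c_N$ depends only on $c_l$. Denote this law by $\mu_c$ when $c_l=c$. Lemma \ref{L:sample}(c), applied to the polynomials $\varphi_l(\cdot,y)$, yields
\[ \EE\,|\varphi_l(\theta,y_l)|=\sum_{c=0}^{J-1}\iint|\varphi_l(\theta,y)|\,\chi_{l,c}(\theta)\,d\nu(\theta)\,d\mu_c(y)\ge\frac{\frac14-\epsilon M_1}{C_0}. \]
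As $(\theta,y_l)\in K$ for all outcomes, restricting to the event $E$ costs at most $N^2\epsilon M_1$.

Now condition on $\lambda\kappa_l$ and on all variables other than $\lambda$ and $\kappa_l$. This fixes $\theta$, $y_l$, $q_l$ and the indicator $1_E$, and leaves $\lambda$ uniformly distributed on a coset of $\UU_{Q_l}$. The mean of $\varphi_l(\theta,y_l+\xi q_l)$ over the circle $|\xi|=1$ is $\varphi_l(\theta,y_l)$. By (vi), its mean over the coset differs from this by at most $\epsilon$. By \eqref{E:close} and (vi), replacing $x_l=y_l+\lambda q_l$ by $x_N$ costs another $\epsilon$. So the conditional expectation of $\varphi_l(\theta,x_N)$ is within $2\epsilon$ of $\varphi_l(\theta,y_l)$. With \eqref{E:const} we conclude that
\[ \EE\big(1_E\,|\varphi_l(\theta,x_N)|\big)\ge\frac1{8C_0}\qquad(l=1,\dots,N). \]
On $E$ the point $(\theta,x_N)$ lies in $K$. The Cauchy--Schwarz inequality and \eqref{E:pars} therefore give
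\[ \frac N{64C_0^2}\le\EE\Big(1_E\sum_{l=1}^N|\varphi_l(\theta,x_N)|^2\Big)\le M_1^2. \]
This contradicts \eqref{E:const}. Hence $K\notin\KK_M$.
\end{proof}

\section{Passing to $A(\Omega)$ and $H^\infty(\Omega)$}

\begin{Thm}\label{T:two}
Every bounded convex domain $\Omega\subset\CC^2$ has the Gleason $A$-property and the Gleason $H^\infty$-property.
\end{Thm}

\begin{proof}
Translate so that $p=0$, and let $f(0)=0$. For $0<t<1$ the function $f(tz)$ is holomorphic near $\overline\Omega$, so (F1) applies to it.

If $f\in H^\infty(\Omega)$, then $f$ is thus the pointwise limit of a uniformly bounded sequence of polynomials that vanish at $0$. Apply Lemma \ref{L:two} to them and use Montel's theorem. If $f\in A(\Omega)$, then $f=\sum_kg_k$ with polynomials $g_k$ that vanish at $0$ and satisfy $\sum\|g_k\|_\Omega<\infty$. Apply Lemma \ref{L:two} to each $g_k$ and sum.
\end{proof}

\begin{Thm}\label{T:counter}
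Let $n\ge7$. There are a bounded strictly convex domain $\Omega\subset\CC^n$ with $C^1$-boundary, containing $0$, and a function $f\in A(\Omega)$ with $f(0)=0$, such that
\[ f\ne z_1f_1+\dots+z_nf_n\quad\text{for all } f_1,\dots,f_n\in H^\infty(\Omega). \]
In fact, the interior of every $K$ in a residual subset of $\KK$ is such a domain. In particular, $\Omega$ can be taken arbitrarily close to the unit ball.
\end{Thm}

\begin{proof}
By Lemmas \ref{L:baire} and \ref{L:dense}, there is a residual set of $K\in\KK$ that are strictly convex, have $C^1$-boundary, and lie in no $\KK_M$. Take such a $K$ and let $\Omega=\inte K$. The tuples $(f_j)\in H^\infty(\Omega)^n$ with $\sum z_jf_j\in A(\Omega)$ form a Banach space. If $(f_j)\mapsto\sum z_jf_j$ mapped it onto $\{f\in A(\Omega):f(0)=0\}$, the open mapping theorem would give $K\in\KK_M$ for some $M$.
\end{proof}

\noindent In the last theorem we use the coefficients and the paths of \cite{LW1}.

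\begin{Thm}\label{T:dini}
Let $\Omega\subset\CC^n$, $n\ge2$, be a bounded linearly convex domain. Suppose it has a $C^1$ defining function $\psi$ whose gradient has a modulus of continuity $\omega$ with $\int_0^1\omega(t)\,dt/t<\infty$. Then $\Omega$ has the Gleason $A$-property and the Gleason $H^\infty$-property.
\end{Thm}

\begin{proof}
We may take $p=0$, and $\omega$ continuous and strictly increasing. Let $f\in H^\infty(\Omega)$ with $f(0)=0$. Put $Df=(D_1f,\dots,D_nf)$ and
\[ G(z)=\int_0^1 (Df)(\lambda z)\,d\lambda, \]
where the path runs from $0$ to $1$ in $\{\lambda:\lambda z\in\Omega\}$. By (F2) such a path exists and its choice is irrelevant. The same path serves for nearby $z$, so $G$ is holomorphic. Clearly $z\cdot G=f$.

Fix $\xi\in\partial\Omega$. A complex hyperplane through $\xi$ that misses $\Omega$ must be the complex tangent plane. As $0\in\Omega$, it follows that $\partial\psi(\xi)\cdot\xi\ne0$. Choose $\mu\in\CC$ and $c>0$ with $|\mu\xi|<1$ and $2\re(\mu\,\partial\psi(\xi)\cdot\xi)<-c$. Let $z\in\overline\Omega$ be near $\xi$, and let $e$ be a unit vector with $\partial\psi(z)\cdot e=0$. For small $s>0$ and small $t\in\CC$, Taylor's formula gives
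\[ \psi\big((1+s\mu)z+te\big)\le-cs+\phi(s)+\phi(|t|),\qquad \phi(t):=2t\,\omega(2t). \]
So there is an $s_0>0$ such that this point lies in $\Omega$ whenever $0<s\le s_0$ and $|t|\le\tau(s):=\phi^{-1}(cs/2)$. By Cauchy's estimate,
\[ |e\cdot(Df)((1+s\mu)z)|\le\|f\|_\Omega/\tau(s). \]
The right side is integrable on $(0,s_0)$: substitute $s=2\phi(\tau)/c$, integrate by parts, and use the condition on $\omega$.

For $z$ near $\xi$, compute $G(z)$ along a fixed path from $0$ to $1+s_0\mu$ in $\{\lambda:\lambda\xi\in\Omega\}$, followed by the segment to $1$. Let $e^1(z),\dots,e^{n-1}(z)$ be a continuous basis of unit vectors for the kernel of $\partial\psi(z)$. By dominated convergence, each $e^k\cdot G$ extends continuously to $\overline\Omega$ near $\xi$. The vectors $e^1(z),\dots,e^{n-1}(z),z$ form a basis of $\CC^n$ there, and $z\cdot G=f$. Hence $G$ is bounded near $\xi$, and it is continuous up to the boundary if $f$ is. Compactness of $\partial\Omega$ completes the proof.
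\end{proof}

\section{Final remarks}

\noindent For the domains of Theorem \ref{T:counter}, the maximal ideal of $A(\Omega)$ at $0$ is not finitely generated at all. Indeed, surjectivity of a bounded operator is stable under small perturbations. So finitely many generators could be replaced by nearby polynomials vanishing at $0$, and these lie in the ideal generated by the coordinates.

\medskip\noindent
A bounded pseudoconvex domain has the Gleason $H^\infty$-property if every bounded $\overline\partial$-closed $(0,q)$-form, $q\ge1$, has a bounded $\overline\partial$-primitive \cite{Cl}. This solvability therefore fails, for some $q$, on the strictly convex domains of Theorem \ref{T:counter}.

\medskip\noindent
Theorem 2.1 of the preprint \cite{Pa}, read with $k=0$, asserts the Gleason $A$-property for pseudoconvex domains with a Stein neighborhood basis. Bounded convex domains have such a basis, so that assertion is incompatible with Theorem \ref{T:counter}. We have made no use of it.

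\medskip\noindent
Three questions remain open. We do not know whether every bounded convex domain in $\CC^n$ has the Gleason properties when $3\le n\le6$. We do not know whether Theorem \ref{T:two} extends to nonconvex linearly convex domains with $C^1$-boundary. Finally, the category argument gives no explicit modulus of continuity for the normal, so we do not claim that the Dini condition in Theorem \ref{T:dini} is optimal.

\begin{thebibliography}{99}

\bibitem{BF1} Backlund, U. and A. F\"allstr\"om, \emph{The Gleason problem for $A(\Omega)$}, New Zealand J. Math. \textbf{24} (1995), 17--22.

\bibitem{BF2} Backlund, U. and A. F\"allstr\"om, \emph{Counterexamples to the Gleason problem}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{26} (1998), 595--603.

\bibitem{BD} Bonsall, F. F. and J. Duncan, \emph{Complete normed algebras}, Springer, 1973.

\bibitem{Cl} Clos, T. G., \emph{Solvability of the Gleason problem on a class of bounded pseudoconvex domains}, arXiv:2204.01121.

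\bibitem{CP} Crouzeix, M. and C. Palencia, \emph{The numerical range is a $(1+\sqrt2)$-spectral set}, SIAM J. Matrix Anal. Appl. \textbf{38} (2017), 649--655.

\bibitem{FO} Forn\ae ss, J. E. and N. \O vrelid, \emph{Finitely generated ideals in $A(\Omega)$}, Ann. Inst. Fourier (Grenoble) \textbf{33} (1983), no. 2, 77--85.

\bibitem{Gl} Gleason, A. M., \emph{Finitely generated ideals in Banach algebras}, J. Math. Mech. \textbf{13} (1964), 125--132.

\bibitem{Gr} Grang\'e, M., \emph{Diviseurs de Leibenson et probl\`eme de Gleason pour $H^\infty(\Omega)$ dans le cas convexe}, Bull. Soc. Math. France \textbf{114} (1986), 225--245.

\bibitem{Ho} H\"ormander, L., \emph{Notions of convexity}, Birkh\"auser, Boston, 1994.

\bibitem{Kh} Khenkin, G. M., \emph{Approximation of functions in pseudoconvex domains and a theorem of Z. L. Leibenzon} (Russian), Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{19} (1971), 37--42.

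\bibitem{Ki} Kiri, R., \emph{Von Neumann type inequalities for NC operator balls}, arXiv:2610.20355.

\bibitem{Kl} Klee, V., \emph{Some new results on smoothness and rotundity in normed linear spaces}, Math. Ann. \textbf{139} (1959), 51--63.

\bibitem{LW1} Lemmers, O. and J. Wiegerinck, \emph{Solving the Gleason problem on linearly convex domains}, arXiv:math/0106235.

\bibitem{LW2} Lemmers, O. and J. Wiegerinck, \emph{Reinhardt domains and the Gleason problem}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{30} (2001), 405--414.

\bibitem{LS} Lorist, E. and F. Schwenninger, \emph{A solution to Crouzeix's conjecture}, arXiv:2608.03841.

\bibitem{No} Noell, A., \emph{The Gleason problem for domains of finite type}, Complex Variables Theory Appl. \textbf{4} (1985), 233--241.

\bibitem{Ov} \O vrelid, N., \emph{Generators of the maximal ideals of $A(\overline D)$}, Pacific J. Math. \textbf{39} (1971), 219--223.

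\bibitem{Pa} Patel, S. R., \emph{Corona and Gleason problems for certain Banach spaces of holomorphic functions}, arXiv:2611.02949.

\end{thebibliography}
\end{document}
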